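# A one-page proof of weak uniqueness by noise for singular stochastic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertacco, Orrieri and Scarpa proved uniqueness in law for $dX+AX\,dt=B(X)\,dt+G\,dW$, where $B:D(A^\alpha)\to D(A^{-\beta})$ is bounded and measurable, $G$ has range $D(A^\delta)$, and $\beta+\delta<1/2$. We prove this in one page, using a Gaussian integration by parts and the fundamental theorem of calculus. A short localisation treats unbounded drifts, with no continuity assumption. Their theorem on local solutions, read literally, is equivalent to pathwise uniqueness, so we prove that too.

## 1. Introduction

### Setting

On a separable Hilbert space $H$, consider
$$dX+AX\,dt=B(X)\,dt+G\,dW,\qquad X_0=x.$$
Here $W$ is a cylindrical Wiener process for a filtration $(\mathcal F_t)$ satisfying the usual conditions. Put $S_t=e^{-tA}$ and $Z_t=\int_0^tS_{t-s}G\,dW_s$. Throughout we assume:

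**(A)** There are an orthonormal basis $(e_k)$ and constants $c_0>0$ and $\beta,\delta\ge0$ such that
$$Ae_k=\lambda_ke_k,\quad \lambda_k\ge0,\qquad Ge_k=g_ke_k,\quad g_k\ge c_0(1+\lambda_k)^{-\delta},\qquad \kappa:=\tfrac12-\beta-\delta>0,$$
and $Z$ has continuous paths in $H$.

Write $H_s=D(A^s)$, with norm $|h|_s^2=\sum_k(1+\lambda_k)^{2s}h_k^2$. A Borel drift defined on $H_\alpha$, $\alpha\ge0$, is extended by zero to a Borel map on $H$.

We say that $X$ *has drift $b$* if $b$ is a progressively measurable $H_{-\beta}$-valued process and
$$X_t=S_tx+\int_0^tS_{t-s}b_s\,ds+Z_t. \tag{1}$$
Bounds on drifts always refer to $|\cdot|_{-\beta}$. A *local solution* is a continuous adapted process that satisfies (1) up to a stopping time $\tau_X$, with $b=B(X)$ square integrable on $[0,T\wedge\tau_X]$ almost surely for every $T$. It is *global* if $\tau_X=\infty$.

The hypotheses (H1)–(H3) of Bertacco, Orrieri and Scarpa [4] imply (A):

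- There $A\ge0$ is self-adjoint with compact resolvent, and $G$ is positive, self-adjoint and commutes with $A$. This gives the common eigenbasis.
- $G$ is bounded and injective with range $D(A^\delta)$. The closed graph theorem gives the lower bound on $g_k$.
- They assume $\int_0^1t^{-2\xi}\|S_tG\|_{HS}^2\,dt<\infty$ for some $\xi\in(0,\frac12)$. This classical condition makes $Z$ continuous, as recalled in Section 3.

### Results

The main theorem is [4, Theorem 2.6], in the numbering of the arXiv version.

**Theorem 1.** *Let $B:H\to H_{-\beta}$ be bounded and Borel, and let $x\in H$. Any two global solutions, possibly on different probability spaces, have the same law on $C(\mathbb R_+;H)$.*

For unbounded drifts we add:

**(L)** $0\le\alpha\le\frac12-\beta$, $x\in H_\alpha$, the map $B:H_\alpha\to H_{-\beta}$ is Borel and locally bounded, and $Z$ has continuous paths in $H_\alpha$.

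As checked in Section 3, (L) holds in both cases of [4, Theorem 2.7]. These are the case $\alpha<\xi$, and the case $(\alpha,\beta)=(\frac12,0)$ with $G$ Hilbert–Schmidt into $H_{\delta'}$ for some $\delta'>0$.

**Theorem 2.** *Assume (L). Let $U\ni x$ be an open subset of $H_\alpha$ on which $B$ is bounded. Take two local solutions, each defined at least up to its exit time from $U$. Stopped at these times, they have the same law. In particular, global solutions are unique in law.*

This is local uniqueness in law in the usual sense. The wording of [4, Theorem 2.7] says more: two local solutions driven by the same $W$ have the same law when stopped at $\tau=\tau_X\wedge\tau_Y$. Here $\tau$ may be replaced by any smaller positive stopping time, even one depending on both solutions. Each coordinate of $X^\tau-Y^\tau$ must then be a local martingale. It is continuous and of finite variation, so it vanishes. The literal statement is therefore equivalent to pathwise uniqueness, and the next theorem covers it.

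**Theorem 3.** *Assume (L), or the hypotheses of Theorem 1. Two local solutions on the same filtered space, with the same $W$ and $x$, coincide almost surely up to $\tau_X\wedge\tau_Y$.*

The uniqueness assertion of [4, Corollary 2.10], for the noise $A^\gamma dW$, is Theorem 1 applied in the space $D(A^{-\gamma})$. We do not treat existence, or the critical case $\beta+\delta=\frac12$.

### Previous work

The only proof of Theorem 1 in this generality that I know is that of [4]. It solves an infinite-dimensional Kolmogorov equation and regularises it. It then proves Schauder and trace-class estimates, establishes convergence by compactness, and takes a joint limit in Itô's formula. Its localisation uses a weak existence theorem.

Addona, Bignamini, Orrieri and Scarpa [1] simplified this method using finite-dimensional Kolmogorov equations. They also reach the critical case, first studied by Priola [13]. Both papers require a locally Hölder drift. For $\alpha=\beta=0$, weak uniqueness goes back to Chojnowska-Michalik and Goldys [5] and to Kunze [11], who uses a perturbation theorem for strong Feller semigroups.

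For bounded measurable $B$ and $\alpha=\beta=\delta=0$, Da Prato, Flandoli, Priola and Röckner [6] proved pathwise uniqueness for almost every initial point. The results of [1, 2] cover every initial point, but require Hölder drifts.

### What is new

Section 2 is the whole proof of Theorem 1. It solves no Kolmogorov equation, constructs no perturbed semigroup, and does not approximate $B$ or use Itô's formula. It compares finite-dimensional distributions directly, so it also avoids Laplace transforms, martingale problems and regular conditional laws.

Two hypotheses of [4] become unnecessary: the $\mathscr L^4$ integrability condition in (H3), and the strong–weak continuity of unbounded drifts. Theorem 3 appears to be new for measurable drifts and arbitrary initial points, even when $\alpha=\beta=\delta=0$. It is not used for Theorems 1 and 2.

The ingredients have classical sources. Bounding a supremum of differences by half of itself comes from Stroock and Varadhan [14]; see also Bass and Perkins [3]. For uniqueness through a Duhamel formula in finite dimensions, see for example [9]. Switching off the drift near the final time is used by Debussche and Romito [8]. Section 4 uses the Zvonkin–Veretennikov, or Itô–Tanaka, identity [10, 15], a form of Davie's estimate [7], and a dyadic decomposition as in [7, 12].

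## 2. Proof of Theorem 1

A *test function* is a smooth function of finitely many coordinates, bounded together with all its derivatives, with values in a finite-dimensional Euclidean space. We use the following standard density fact.

**(D)** Let $\mu$ be a finite Borel measure on $H$. Every Borel map from $H$ to the closed unit ball of a separable Hilbert space is a limit in $\mu$-measure of test functions with values in that ball.

Indeed, project the values onto finitely many basis vectors, condition on finitely many coordinates, and then approximate in $\mathbb R^n$.

For a test function $f$, put $R_tf(y)=\mathbb Ef(S_ty+Z_t)$. The directional derivative $D_hf$ makes sense for every sequence $h=(h_k)$, and $D_hR_tf=R_tD_{S_th}f$.

**Step 1. A Gaussian bound.** Let $0<t\le1$. The coordinates of $Z_t$ are $\sqrt{q_k}\,\gamma_k$, where $q_k=g_k^2\int_0^te^{-2\lambda_ks}ds$ and the $\gamma_k$ are independent standard normal variables. Gaussian integration by parts gives
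$$D_hR_tf(y)=\mathbb E\Big[f(S_ty+Z_t)\sum_kw_kh_k\gamma_k\Big],\qquad w_k=\frac{e^{-\lambda_kt}}{\sqrt{q_k}}, \tag{2}$$
where the sum is over the coordinates on which $f$ depends.

We have $1+\lambda_kt\ge\max\{1,(1+\lambda_k)t\}\ge((1+\lambda_k)t)^{2\beta+2\delta}$. Therefore
$$w_k^{-2}=g_k^2\int_0^te^{2\lambda_ks}ds\ \ge\ t\,g_k^2(1+\lambda_kt)\ \ge\ c_0^2\,t^{2-2\kappa}(1+\lambda_k)^{2\beta}. \tag{3}$$
By Cauchy–Schwarz in (2),
$$|D_hR_tf|\le c_0^{-1}t^{\kappa-1}|h|_{-\beta}\|f\|_\infty. \tag{4}$$

**Step 2. Switching off the drift.** Let $X$ have a bounded drift $b$, and fix $r\le t$. For $s\in[r,t]$ put
$$V_s=X_t-\int_s^tS_{t-u}b_u\,du=S_{t-s}X_s+\int_s^tS_{t-u}G\,dW_u.$$
By the first expression and the fundamental theorem of calculus,
$$f(X_t)=f(V_r)+\int_r^tD_{S_{t-s}b_s}f(V_s)\,ds.$$
The stochastic integral in the second expression is independent of $\mathcal F_s$ and has the law of $Z_{t-s}$. Conditioning the integrand on $\mathcal F_s$, we obtain
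$$\mathbb E[f(X_t)\mid\mathcal F_r]=R_{t-r}f(X_r)+\mathbb E\Big[\int_r^tD_{b_s}R_{t-s}f(X_s)\,ds\Bigm|\mathcal F_r\Big]. \tag{5}$$

**Step 3. Comparing two solutions.** Let $X,Y$ be solutions and let $B$ be bounded by $M$. Choose $\ell\in(0,1]$ with $Mc_0^{-1}\ell^\kappa/\kappa\le\frac12$. Define
$$d_m=\sup\Big|\mathbb E\prod_{i=0}^mf_i(X_{t_i})-\mathbb E\prod_{i=0}^mf_i(Y_{t_i})\Big|.$$
The supremum is over all Borel $f_i:H\to[-1,1]$ and all times $0=t_0\le\dots\le t_m$ with gaps at most $\ell$. Clearly $d_0=0$ and $d_m\le2$.

Let $m\ge1$. By (D), applied to the sum of the laws of $X_{t_m}$ and $Y_{t_m}$, we may take $f=f_m$ to be a test function. Write $r=t_{m-1}$, $t=t_m$ and $F(X)=\prod_{i<m}f_i(X_{t_i})$. By (5),
$$\mathbb E[F(X)f(X_t)]=\mathbb E[F(X)R_{t-r}f(X_r)]+\int_r^t\mathbb E[F(X)\psi_s(X_s)]\,ds, \tag{6}$$
where $\psi_s(y)=D_{B(y)}R_{t-s}f(y)$. The same identity holds for $Y$.

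Subtract the two identities. The first terms on the right differ by at most $d_{m-1}$, since $R_{t-r}f$ can be absorbed into $f_{m-1}$. The function $\psi_s$ is Borel, so the integrands differ by at most $\|\psi_s\|_\infty d_m$. By (4), $\int_r^t\|\psi_s\|_\infty ds\le\frac12$. Hence
$$d_m\le d_{m-1}+\tfrac12d_m.$$

By induction, $d_m=0$ for all $m$. Any finite set of times can be refined to have gaps at most $\ell$. Thus $X$ and $Y$ have the same finite-dimensional distributions, and so the same law on $C(\mathbb R_+;H)$. ∎

## 3. Unbounded drifts

### Path regularity

Suppose that $\sum_kg_k^2(1+\lambda_k)^{2\alpha-1+\nu}<\infty$ for some $\nu\in(0,1]$. For $|t-s|\le1$, the coordinates of $Z$ satisfy
$$\mathbb E|Z^k_t-Z^k_s|^2\le g_k^2\min\{|t-s|,\lambda_k^{-1}\}\le2g_k^2|t-s|^\nu(1+\lambda_k)^{\nu-1}.$$
Since $Z$ is Gaussian, Kolmogorov's criterion makes it continuous in $H_\alpha$.

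This applies in both cases of [4]. If $\alpha<\xi$, take $\nu=2(\xi-\alpha)$ and use $\int_0^1t^{-2\xi}e^{-2\lambda t}dt\ge e^{-2}(1+\lambda)^{2\xi-1}$. In the Hilbert–Schmidt case with $\alpha=\frac12$, take $\nu=\min\{2\delta',1\}$.

Next, if $b\in L^2(0,T;H_{-\beta})$, Cauchy–Schwarz gives
$$\sup_{t\le T}\Big|\int_0^te^{-\lambda_k(t-s)}b^k_s\,ds\Big|^2\le\frac{1+T}{1+\lambda_k}\int_0^T|b_s^k|^2ds.$$
So the eigenfunction expansion of the integral in (1) converges uniformly in $H_{1/2-\beta}$. Under (L), solutions therefore have continuous paths in $H_\alpha$.

### Continuing local solutions

Let $X,Y$ solve the equation up to stopping times $\sigma_X,\sigma_Y$, with drifts bounded by $M$ before these times. Apply (D) to the measure
$$\mu=\int_0^\infty e^{-s}\big(\mathbb P(X_s\in\cdot\,,\ s<\sigma_X)+\mathbb P(Y_s\in\cdot\,,\ s<\sigma_Y)\big)\,ds.$$
We get test functions $B_n\to B$ in $\mu$-measure. Each is bounded by $M$ and takes values in the span of finitely many $e_k$.

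Since $B_n:H\to H$ is Lipschitz, pathwise Picard iteration gives a unique process $X^n$ with drift
$$1_{s<\sigma_X}B(X_s)+1_{s\ge\sigma_X}B_n(X^n_s).$$
This drift is bounded by $M$, and $X^n=X$ up to $\sigma_X$. The drift can also be written as $B_n(X_s^n)+\zeta^n_s$, where, by bounded convergence,
$$\zeta^n_s=1_{s<\sigma_X}(B-B_n)(X_s)\longrightarrow0\quad\text{in }L^{2/\kappa}(\Omega\times[0,T];H_{-\beta})\text{ for every }T. \tag{7}$$
Define $Y^n$ in the same way.

### Proof of Theorem 2

Let $\sigma_X,\sigma_Y$ be the exit times from $U$. Repeat Step 3 for $X^n$, $Y^n$ and $B_n$. Identity (6) acquires an error of size at most
$$c_0^{-1}\int_r^t(t-s)^{\kappa-1}\,\mathbb E|\zeta_s^n|_{-\beta}\,ds.$$
By Hölder's inequality and (7), this tends to zero uniformly for $t\le m\ell$. Thus $d_m^n\le d_{m-1}^n+\frac12d_m^n+o(1)$, and $d_m^n\to0$ as $n\to\infty$ for every $m$.

Fix $T$ and a product $F(X)=\prod_if_i(X_{t_i})$ with all $t_i\le T$. For $j\ge1$ let $\chi=1\wedge j\operatorname{dist}_{H_\alpha}(\cdot,H_\alpha\setminus U)$. For a finite set $\pi\subset[0,T]$,
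$$\min_{s\in\pi}\chi(X^n_s)=\int_0^1\prod_{s\in\pi}1_{\chi(X^n_s)>z}\,dz$$
is an average of products. Hence
$$\mathbb E\big[F(X^n)\min_{s\in\pi}\chi(X_s^n)\big]-\mathbb E\big[F(Y^n)\min_{s\in\pi}\chi(Y_s^n)\big]\longrightarrow0. \tag{8}$$

The map $u\mapsto S_u\in\mathscr L(H_{-\beta},H_\alpha)$ is continuous on $(0,T]$, and its norm is $O(u^{-\alpha-\beta})$, which is integrable. The drifts are bounded by $M$. So $X^n-Z$ has a deterministic modulus of continuity in $H_\alpha$ on $[0,T]$, independent of $n$, and likewise for $Y^n$. Refining $\pi$, we may therefore replace it by $[0,T]$ in (8).

The two expectations then do not depend on $n$. Indeed, the first minimum is zero if $\sigma_X\le T$, and otherwise $X^n=X$ on $[0,T]$. So they are equal, and letting $j\to\infty$ gives
$$\mathbb E[F(X);\ \sigma_X>T]=\mathbb E[F(Y);\ \sigma_Y>T].$$
By a monotone class argument, this holds for every bounded Borel function $F$ of the path on $[0,T]$.

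Now stop each path at the last point of $2^{-i}\mathbb Z\cap[0,i]$ strictly before its exit time. Subtracting the identities at consecutive grid points shows that these stopped paths have the same law. Letting $i\to\infty$ proves the first assertion.

For global solutions, take $U$ to be the interior of $\{|B|_{-\beta}\le M\}$ in $H_\alpha$ and let $M\to\infty$. These open sets increase to $H_\alpha$, so the exit times tend to infinity. ∎

## 4. Arbitrary lifetimes: pathwise uniqueness

In this section $C$ depends only on $M$, $c_0$ and $\kappa$. Put
$$\|h\|^2=\sum_k\frac{h_k^2}{g_k^2},\qquad \nabla f=(g_kD_{e_k}f)_k,\qquad|\nabla f|^2=\sum_kg_k^2|D_{e_k}f|^2.$$
Then $|D_hf|\le\|h\|\,|\nabla f|$ and $\|S_th\|\le\|h\|$. For $0<t\le1$ and vector-valued test functions with $|f|\le1$,
$$\|S_th\|\le c_0^{-1}t^{\kappa-1/2}|h|_{-\beta},\qquad|\nabla R_tf|\le t^{-1/2},\qquad|\nabla D_hR_tf|\le2t^{-1}\|h\|. \tag{9}$$
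The first bound follows from (3) and $e^{2\lambda_kt}\ge1+\lambda_kt$. The second follows from (2), the bound $g_kw_k\le t^{-1/2}$, and Bessel's inequality for $(\gamma_k)$ applied to each component of $f$. For the third, apply the second twice in $D_hR_tf=R_{t/2}D_{S_{t/2}h}R_{t/2}f$.

Let $[a,c]$ have length $\eta\le1$, and let $f_s(y)$ be a test function of $(s,y)$ with $|f|\le1$. Put
$$v_r=\int_r^cR_{s-r}f_s\,ds.$$
This smooth function depends on finitely many coordinates. It satisfies $v_c=0$ and $(\partial_r+L)v=-f$, where $L=\sum_k(\frac12g_k^2\partial_k^2-\lambda_ky_k\partial_k)$. If $X$ has a bounded drift $b$, the finite-dimensional Itô formula gives
$$\int_a^cf_r(X_r)\,dr=v_a(X_a)+\int_a^cD_{b_r}v_r(X_r)\,dr+\int_a^c\nabla v_r(X_r)\,dW_r. \tag{10}$$

The key estimate controls second derivatives of $v$ on average, using only $|f|\le1$.

**Lemma 4.** *Let $X$ have drift bounded by $M$. Let $[p,q]\subset[a,c]$, let $h$ be $\mathcal F_p$-measurable, and put $\theta=\kappa/2$. Then*
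$$\mathbb E\int_p^q|\nabla D_{S_{r-p}h}v_r(X_r)|^2dr\le C\eta^\theta(q-p)^{1-\theta}\,\mathbb E\|h\|^2.$$

*Proof.* First let $h$ be deterministic with $\|h\|\le1$. Write
$$h(r)=S_{r-p}h,\qquad\phi_r=|\nabla D_{h(r)}v_r|^2,\qquad\Phi_{s,t}=\int_s^tR_{r-s}\phi_r\,dr.$$

*Zero drift.* We claim that, everywhere on $H$,
$$0\le\Phi_{s,t}\le C\eta^\theta(t-s)^{1-\theta}\qquad(p\le s<t\le q). \tag{11}$$
Replacing $h$ by $h(s)$, it suffices to treat $[s,t]=[p,q]$.

Split the integral defining $v_r$ at $q$. By (9), the part over $[q,c]$ contributes at most $2\log(\eta/(q-r))$ to $|\nabla D_{h(r)}v_r|$. The square of this bound has integral at most $C\eta^\theta(q-p)^{1-\theta}$ over $[p,q]$.

The other part contributes $\nabla u_r$, where
$$u_r=D_{h(r)}\int_r^qR_{s-r}f_s\,ds=\int_r^qR_{s-r}D_{h(s)}f_s\,ds.$$
The first expression and (9) give $|u_r|\le2\sqrt{q-p}$. The second gives
$$(\partial_r+L)|u_r|^2=|\nabla u_r|^2-2\langle u_r,D_{h(r)}f_r\rangle.$$
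Apply $R_{r-p}$ and integrate over $[p,q]$. The left side integrates to $-|u_p|^2\le0$, so
$$I:=\int_p^qR_{r-p}|\nabla u_r|^2dr\le2\int_p^qR_{r-p}\langle u_r,D_{h(r)}f_r\rangle\,dr.$$
By the product rule and $2|\nabla u_r|\le\frac12|\nabla u_r|^2+2$,
$$2\langle u_r,D_{h(r)}f_r\rangle\le2D_{h(r)}\langle u_r,f_r\rangle+\tfrac12|\nabla u_r|^2+2.$$
Also, by (9),
$$R_{r-p}D_{h(r)}\langle u_r,f_r\rangle=D_hR_{r-p}\langle u_r,f_r\rangle\le2\sqrt{q-p}\,(r-p)^{-1/2}.$$
Thus $I\le8(q-p)+\frac12I+2(q-p)$. As $I$ is finite, $I\le20(q-p)$. This proves (11).

*Adding the drift.* Apply (5) to each $\phi_r$ and integrate in $r$:
$$\mathbb E\Big[\int_p^q\phi_r(X_r)\,dr\Bigm|\mathcal F_p\Big]=\Phi_{p,q}(X_p)+\mathbb E\Big[\int_p^qD_{b_s}\Phi_{s,q}(X_s)\,ds\Bigm|\mathcal F_p\Big].$$
With $\rho_j=2^{-j}(q-s)$, the semigroup property gives
$$\Phi_{s,q}=\sum_{j\ge1}R_{\rho_j}\Phi_{s+\rho_j,\,s+2\rho_j}.$$
By (4) and (11),
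$$|D_{b_s}\Phi_{s,q}|\le C\eta^\theta\sum_{j\ge1}\rho_j^{\kappa-\theta}\le C\eta^\theta.$$
So the conditional expectation is at most $C\eta^\theta(q-p)^{1-\theta}$.

That conditional expectation is a quadratic form in finitely many coordinates of $h$. Almost surely, it is therefore at most $C\eta^\theta(q-p)^{1-\theta}\|h\|^2$ for all $h$ simultaneously. Substitute an $\mathcal F_p$-measurable $h$ and take expectations. ∎

**Proposition 5.** *There is $T\in(0,1]$, depending only on $M,c_0,\kappa$, with the following property. Let $B$ be Borel and bounded by $M$. Let $X,Y$ be driven by the same $W$, with drifts $B(X)+\zeta$ and $B(Y)+\tilde\zeta$ bounded by $M$. If $X_{t_0}=Y_{t_0}$, then*
$$\big(\mathbb E\|X_t-Y_t\|^2\big)^{1/2}\le C\varepsilon\qquad(t_0\le t\le t_0+T),$$
*where $\varepsilon$ is the sum of the norms of $\zeta$ and $\tilde\zeta$ in $L^2(\Omega\times[t_0,t_0+T];H_{-\beta})$.*

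*Proof.* Write $\Delta=X-Y$ and $[h]=(\mathbb E\|h\|^2)^{1/2}$. Define
$$J_{a,c}(f)=\int_a^c\big(f_s(X_s)-f_s(Y_s)\big)\,ds,\qquad N=\sup\frac{\|J_{a,c}(f)\|_{L^2(\Omega)}}{\sqrt{c-a}}.$$
The supremum is over $t_0\le a<c\le t_0+T$ and all Borel $f$ with values in the unit ball of $\ell^2$. Clearly $N\le2$. By (D), applied on $\mathbb R\times H$, test functions give the same supremum.

*Step 1: $N$ controls $\Delta$.* We have
$$\Delta_c-S_{c-a}\Delta_a=\int_a^cS_{c-s}\big(B(X_s)-B(Y_s)+\zeta_s-\tilde\zeta_s\big)\,ds.$$
Split $[a,c)$ into the intervals $[c-2\rho,c-\rho)$ with $\rho=2^{-j}(c-a)$, $j\ge1$. On each of them, the function $f_s=G^{-1}S_{c-s}B$ is bounded by $C\rho^{\kappa-1/2}$, by (9). So the $B$ terms contribute at most $CN\rho^\kappa$ there. The $\zeta$ terms contribute at most $C\varepsilon(c-a)^\kappa$ in total, by (9) and Cauchy–Schwarz. Summing, and using $\Delta_{t_0}=0$ for the second bound,
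$$[\Delta_c-S_{c-a}\Delta_a]\le C(N+\varepsilon)(c-a)^\kappa,\qquad\sup_{t_0\le t\le t_0+T}[\Delta_t]\le C(N+\varepsilon)T^\kappa. \tag{12}$$

*Step 2: $\Delta$ controls $N$.* Let $f$ be a test function with $|f|\le1$, and put $\eta=c-a$. Subtracting (10) for $X$ and $Y$ gives
$$\begin{aligned}J_{a,c}(f)={}&\big(v_a(X_a)-v_a(Y_a)\big)+J_{a,c}(D_Bv)+\int_a^c\big(D_{\zeta_r}v_r(X_r)-D_{\tilde\zeta_r}v_r(Y_r)\big)\,dr\\&+\int_a^c\big(\nabla v_r(X_r)-\nabla v_r(Y_r)\big)\,dW_r,\end{aligned}$$
where $(D_Bv)_r(y)=D_{B(y)}v_r(y)$. By (9) and (4), $|\nabla v|\le2\sqrt\eta$ and $|D_hv|\le CT^\kappa|h|_{-\beta}$. Each of the first three terms therefore has $L^2$ norm at most $C\sqrt\eta\,T^\kappa(N+\varepsilon)$. This uses, in turn, (12), the definition of $N$, and Cauchy–Schwarz.

By Itô's isometry, the $L^2$ norm of the last term is at most
$$\int_0^1\big\|\nabla D_{\Delta_r}v_r(Y_r+z\Delta_r)\big\|_{L^2(\Omega\times[a,c])}\,dz. \tag{13}$$
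Each process $Y+z\Delta$ has drift bounded by $M$, so Lemma 4 applies to it.

Divide $[a,c)$ into $2^j$ equal half-open intervals, and let $r_j$ be the left endpoint of the one containing $r$. Telescoping gives, coordinatewise,
$$\Delta_r=\sum_{j\ge0}S_{r-r_j}h^j,\qquad h^0=\Delta_a,\qquad h^j=\Delta_{r_j}-S_{r_j-r_{j-1}}\Delta_{r_{j-1}}\quad(j\ge1).$$
On each interval of generation $j$, the vector $h^j$ does not depend on $r$ and is measurable at the left endpoint. By (12), $[h^j]\le C(N+\varepsilon)T^\kappa2^{-j\kappa}$. Applying Lemma 4 on each of the $2^j$ intervals bounds (13) by
$$C\sum_{j\ge0}\big(2^j\eta^\theta(2^{-j}\eta)^{1-\theta}\big)^{1/2}(N+\varepsilon)T^\kappa2^{-j\kappa}=C\sqrt\eta\,T^\kappa(N+\varepsilon)\sum_{j\ge0}2^{-j(\kappa-\theta/2)}.$$
The series converges. Altogether $N\le CT^\kappa(N+\varepsilon)$. Choose $T$ with $CT^\kappa\le\frac12$. Then $N\le\varepsilon$, and (12) finishes the proof. ∎

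### Proof of Theorem 3

Put $\tau=\tau_X\wedge\tau_Y$ and
$$\sigma=\tau\wedge\inf\{t\le\tau:\ |B(X_t)|_{-\beta}\vee|B(Y_t)|_{-\beta}>M\}.$$
This is a stopping time by the début theorem. Under (L), the paths are continuous in $H_\alpha$ and $B$ is bounded on compact subsets of $H_\alpha$. So, almost surely, for each $t$ we have $\sigma\wedge t=\tau\wedge t$ once $M$ is large. For bounded $B$ this is immediate. It therefore suffices to prove $X=Y$ up to $\sigma$.

Continue both solutions after $\sigma$ as in Section 3, obtaining $X^n$ and $Y^n$. Suppose that $X=Y$ on $[0,t_0\wedge\sigma]$, which is true for $t_0=0$. Then $X^n$ and $Y^n$ solve the same Lipschitz equation on $[0,t_0]$, so $X^n_{t_0}=Y^n_{t_0}$.

Proposition 5, applied with $B_n$, and (7) give $\mathbb E\|X^n_t-Y^n_t\|^2\to0$ for $t\in[t_0,t_0+T]$. On $\{t\le\sigma\}$, this difference equals $X_t-Y_t$ for every $n$. By continuity of paths, $X=Y$ on $[0,(t_0+T)\wedge\sigma]$ almost surely. Since $T$ does not depend on $t_0$, induction completes the proof. ∎
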